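\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\eps}{\epsilon}
\newcommand{\ra}{\rightarrow}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Res}{\operatorname{Res}}
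\newcommand{\NS}{{\rm NS}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\SL}{{\rm SL}}

\title[Density of sections]{Density of sections on K3-fibered
Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the sections of a non-isotrivial K3 fibration are Zariski
dense as soon as one of them has nonpositive canonical degree. In
particular, on a Calabi-Yau threefold such a fibration has either no
sections or a dense set of them. No generality assumption is made, and
the ground field is any algebraically closed field of characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $k$ be an algebraically closed field of characteristic zero and $X$ a
K3 surface over $k(t)$. Choose a smooth projective threefold $\cS$ and a
morphism $\pi:\cS\ra\bP^1$ with generic fiber $X$; we call this a
{\em K3 fibration}. The rational points of $X$ are the sections of $\pi$.
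Campana's conjectures \cite{Ca} predict that they become Zariski dense
after a finite extension of $k(t)$. This is obvious when $\pi$ is
isotrivial. When $X$ is elliptic or has infinitely many automorphisms,
one can make new points from old ones \cite{BT}. A general K3 surface
offers no such operation.

The space of sections has expected dimension $-K_{\cS}\cdot\sigma$ at
$\sigma$. Hassett and Tschinkel \cite{HT} proved density for very general
pencils of K3 surfaces of degree at most $18$, where this number is one.
Z.~Li \cite{Li} treated certain very general Calabi-Yau threefolds, where
it is zero. Results of this kind exclude countably many unspecified
subvarieties of a parameter space. They do not decide the question for a
given surface, and it was left open in \cite{HT} whether any pencil
defined over $\bar{\bQ}$ is sufficiently general.

We prove density whenever the expected dimension is nonnegative:

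\begin{theo}\label{theo:main}
Let $\pi:\cS\ra\bP^1$ be a non-isotrivial K3 fibration over $k$. If $\pi$
has a section $\sigma$ with $K_{\cS}\cdot\sigma\le 0$, then the sections
of $\pi$ are Zariski dense in $\cS$.
\end{theo}

\begin{coro}\label{coro:CY}
Let $\cS$ be a smooth projective threefold with numerically trivial
canonical class. A non-isotrivial K3 fibration on $\cS$ has either no
sections or a Zariski-dense set of sections.
\end{coro}

\begin{coro}\label{coro:pencil}
Every non-isotrivial pencil of K3 surfaces, in the sense of \cite{HT}, has
Zariski-dense sections. This includes pencils over $\bar{\bQ}$ whose
generic member has geometric N\'eron-Severi rank one.
\end{coro}

Note that the points are dense over $k(t)$ itself. The Calabi-Yau case is
the essential one: there the given section may be rigid and may meet no
rational curve in any given fiber, and the threefold may have no
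deformations. We do not settle potential density for all K3 surfaces over
function fields; Section~\ref{sect:limit} says what remains.

\

Here is the plan of the paper. Since $\cS$ is fixed, we vary the
characteristic. We glue rational curves in the fibers to a section modulo
$p$ and lift the union to characteristic zero. Lifting rigid stable maps is
the method of Bogomolov, Hassett, and Tschinkel \cite{BHT} for rational
curves on a single K3 surface. Attaching further curves to force rigidity
is an idea of J.~Li and Liedtke \cite{LL}, developed by Chen, Gounelas, and
Liedtke \cite{CGL}. On a threefold there are two new difficulties: curves
need not meet, and a union of rigid curves need not be rigid.

Section~\ref{sect:deform} contains the normal bundle computations.
Section~\ref{sect:k3} produces many immersed rational curves on K3 surfaces
with two genus one fibrations, by multiplying multisections as in
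\cite{BT}. Section~\ref{sect:good} shows that such surfaces occur in every
non-isotrivial family; here we follow Verbitsky \cite{Ve} in applying
Ratner's theorem to periods. In Section~\ref{sect:modp} we show that, if
sections were not dense, then reduction modulo a large prime could create
neither a new incidence between a section and a vertical curve nor a new
infinitesimal deformation of their union. Section~\ref{sect:proof} shows
that one of these two things always happens.

\

\noindent{\bf Convention:} When we work over $\bC$, the letter $A$ denotes a
finitely generated subring of $\bC$, smooth over $\bZ$. We take it large
enough that the finitely many objects under discussion are defined over $A$
and keep their stated constructible properties in every geometric fiber.
For a maximal ideal $\fp\subset A$, a subscript $\fp$ denotes base change
to an algebraic closure of $A/\fp$, and $\hat A$ is the completed strict
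henselization of $A$ at $\fp$.

\section{Deformation theory}
\label{sect:deform}

In this section $\pi:\cS\ra\bP^1$ is a K3 fibration over an algebraically
closed field of any characteristic.

Let $C$ be a connected nodal curve of arithmetic genus zero and
$f:C\ra\cS$ an unramified morphism. The normal sheaf $\cN_f$ is locally free
of rank two, with determinant $\omega_C\otimes f^*\omega_{\cS}^{-1}$. First
order deformations of $(C,f)$ are given by $H^0(\cN_f)$, and obstructions lie
in $H^1(\cN_f)$. Suppose that $C=C'\cup_x C''$ and $f'=f|_{C'}$. We recall the
following local facts (see \cite[\S 2]{GHS}, \cite[\S 2]{HT}):
\begin{itemize}
\item $\cN_f|_{C'}$ is the sheaf of sections of $\cN_{f'}$ with at most a
simple pole at $x$ in the direction of $C''$;
\item a section of $\cN_f$ has a pole at $x$ along $C'$ if and only if it
has one along $C''$;
\item a regular section of $\cN_{f'}$ vanishes at $x$ as a section of
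$\cN_f|_{C'}$ if and only if its value at $x$ is in the direction of $C''$.
\end{itemize}

A {\em chain} is an unramified morphism $g:L\ra S$ to a smooth fiber
$S=\cS_b$, where $L=L_1\cup\dots\cup L_n$ is a chain of smooth rational
curves. A chain {\em through} $x\in S$ comes with a smooth point of $L$,
lying on $L_1$ and mapping to $x$. Fix a nonzero two-form on $S$ and a
local parameter $t$ at $b$. The normal bundle of $g$ in $S$ is then
$\omega_L$, and we have an extension
\begin{equation}\label{eq:mass}
0\ra\omega_L\ra\cN_g\stackrel{dt}{\longrightarrow}\cO_L\ra 0.
\end{equation}
Its class in $H^1(\omega_L)$ is a scalar $\mu(g)$, which we call the
{\em mass} of $g$. Clearly
$$\mu(g)\neq 0\iff H^0(\cN_g)=H^1(\cN_g)=0.$$
As in \cite[\S 3]{HT}, the extension (\ref{eq:mass}) is induced by the
Kodaira-Spencer class $\kappa\in H^1(\cT_S)\simeq H^1(\Omega^1_S)$, and
$\mu(g)$ is the pairing of $\kappa$ with the class of $g_*L$. Thus mass
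is an additive function on $\mathrm{Pic}(S)$. Over $\bC$, the mass of a class
$\beta$ is, up to a fixed nonzero factor, the derivative at $b$ of the period
of $\beta$.

Let $y$ be a smooth point of $L$. Since $\omega_L(y)$ has no cohomology, a
section $\nu$ of $\cN_g$ with at most a simple pole at $y$, in the
direction of $\omega_L$, is determined by the constant $dt(\nu)$, which is
arbitrary. Computing the class of (\ref{eq:mass}) by means of $\nu$ gives,
with the appropriate sign convention,
\begin{equation}\label{eq:res}
\Res_y\nu=\mu(g)\,dt(\nu).
\end{equation}

\begin{defi}
A {\em comb} is an unramified morphism $f:C\ra\cS$ obtained from a section
$\sigma$ with $K_{\cS}\cdot\sigma=0$ (the {\em handle}) by attaching chains
(the {\em teeth}) through $n\ge 0$ distinct points of $\sigma$. A chain is
{\em simple} if each subchain obtained by deleting an initial segment,
possibly empty, has nonzero mass. A comb is {\em simple} if its teeth are.
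\end{defi}

For a comb we have $\det\cN_f\simeq\omega_C$, and hence
$h^0(\cN_f)=h^1(\cN_f)$. Combs have no automorphisms and form an open
subscheme $\cM$ of the space of stable maps. Under generization the number
of teeth does not increase, and simple combs remain simple. We shall often
use the following observation:
\begin{enumerate}
\item[$(\dagger)$] If a comb $f'$ specializes to $f$, then the closure of the
handle of $f'$ contains the handle of $f$. If the node joining a tooth of $f$
to the handle is smoothed in $f'$, this closure also contains the first
component of that tooth.
\end{enumerate}

\begin{lemm}\label{lemm:lift}
Let $\pi$ be defined over $A$ and let $f$ be an isolated point of $\cM_{\fp}$.
Then the complete local ring of $\cM_{\hat A}$ at $f$ is finite and flat
over $\hat A$. In particular, $f$ is a specialization of a comb defined over
a field containing $A$.
\end{lemm}
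\begin{proof}
This ring is a quotient of $\hat A[[z_1,\dots,z_h]]$ by $h$ equations, where
$h=h^0(\cN_f)=h^1(\cN_f)$. Its closed fiber is Artinian. So it is finite over
$\hat A$, and the equations form a regular sequence in the closed fiber,
which gives flatness.
\end{proof}

\begin{lemm}\label{lemm:comb}
Let $f:C\ra\cS$ be a comb with handle $\sigma$ and $n$ teeth.
\begin{enumerate}
\item $h^0(\cN_{\sigma})\le h^0(\cN_f)+n$.
\item If $f$ is simple, a nonzero $\xi\in H^0(\cN_f)$ has fewer than
$h^0(\cN_f)+n$ zeros on the handle.
\item Let $x$ be a point of the handle carrying no tooth, and let $f^+$ be
obtained by attaching a chain $g$ of nonzero mass through $x$. Then
$h^0(\cN_{f^+})\le h^0(\cN_f)+1$. If some $\xi\in H^0(\cN_f)$ has its value at
$x$ outside the tangent line of $g$, then $h^0(\cN_{f^+})<h^0(\cN_f)$.
\end{enumerate}
\end{lemm}
\begin{proof}
(1) A section of $\cN_\sigma$ whose value at each of the $n$ nodes is tangent
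to the tooth extends by zero to $C$.

(2) If $\xi$ vanished identically on the handle, it would have no poles on the
teeth, and so would vanish there too. If it has $z$ zeros on the handle, it
spans a line subbundle of degree at least $z$. The sections of this
subbundle vanishing at the nodes extend by zero, so $h^0(\cN_f)\ge z+1-n$.

(3) For the same reason, restriction from $H^0(\cN_{f^+})$ to
$H^0(\cN_{f^+}|_C)$ is injective. This gives the first inequality. For the
second, let $\nu\in H^0(\cN_{f^+})$. Then $\xi\wedge\nu|_C$ lies in
$H^0(\omega_C(x))=0$, so $\nu$ has no pole at $x$. Hence $\nu$ vanishes on the
new tooth, and $\nu|_C$ is a section of $\cN_f$ whose value at $x$ is
tangent to $g$. Such sections form a proper subspace of $H^0(\cN_f)$.
\end{proof}

The next lemma says that infinitesimal rigidity can be destroyed by
adjusting a single mass.

\begin{lemm}\label{lemm:det}
Let $f_0:C_0\ra\cS$ be a comb with $H^0(\cN_{f_0})=0$, and $x$ a point of its
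handle carrying no tooth. Let $g_0:\bP^1\ra\cS_b$ be an irreducible chain of
mass $\mu_0\neq0$ with $g_0(\infty)=x$. There are an affine coordinate $\tau$
on $\bP^1\setminus\{\infty\}$ and a scalar $u$ with the following property.
Prolong $g_0$ by a chain $g'$ of mass $\mu$, attached at $\tau=y$, and attach
the resulting chain to $f_0$ to form a comb $f$. Then
$$H^0(\cN_f)=0\iff u\mu_0+(u+y^2)\mu\neq 0.$$
\end{lemm}
\begin{proof}
The extension (\ref{eq:mass}) for $g_0$ does not split. We may therefore
identify $\cN_{g_0}$ with the sheaf of pairs of functions $(\alpha,\beta)$
vanishing at $\infty$, in such a way that $dt=\tau\alpha-\beta$. Its fiber at
$\infty$ has coordinates $(\tau\alpha,\tau\beta)$. The handle is transverse
to $\cS_b$, so its direction is $(1,\lambda)$ for some $\lambda$. Replacing
$(\tau,\beta)$ by $(\tau-\lambda,\beta-\lambda\alpha)$, we arrange that
$\lambda=0$.

The fiber of $\cN_f$ at this node now has coordinates $(\alpha,\tau\beta)$.
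As $\cN_{f_0}$ has no cohomology, $H^0(\cN_f|_{C_0})$ is spanned by one
section, which has a pole at $x$. We scale it so that its value is $(1,u)$.
The scalar $u$ depends only on $f_0$ and $g_0$.

The sections of $\cN_f$ over the component $\bP^1$ are
$$\nu=z\,(1,0)+\frac{r}{\tau-y}\,(1,y),\qquad dt(\nu)=z\tau+r,$$
with $z$ and $r$ scalars. The value of $\nu$ at $\infty$ is $(z,ry)$. So
$\nu$ extends over $C_0$ exactly when
$$uz-yr=0.$$
At the node $y$, the functions $dt$ and $\Res_y$ are coordinates on the fiber
of $\cN_f$. The values of $dt$ on the two branches agree and the residues are
opposite, as one checks on a regular vector field and on a local generator
of the dualizing sheaf. Formula (\ref{eq:res}), applied to the second summand
of $\nu$, gives $\Res_y\nu=\mu_0r$. Applied to $g'$, it shows that $\nu$
extends over $g'$ exactly when
$$\mu_0r+\mu(zy+r)=0.$$
Both extensions are unique. The determinant of these two equations in $(z,r)$
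is $u\mu_0+(u+y^2)\mu$.
\end{proof}

If the data are over $\bC$, the choices in this proof can be made over $A$.
The same $\tau$ and $u$ then serve modulo every $\fp$.

\section{K3 surfaces}
\label{sect:k3}

A genus one fibration $\eps:S\ra\bP^1$ on a projective K3 surface is
{\em nodal} if its singular fibers are $24$ irreducible nodal curves. Its
$j$-invariant then has degree $24$. The group scheme
$J=\mathrm{Pic}^0(S/\bP^1)$ acts on $S$, and the smooth locus $S^\circ$ of
$\eps$ is a $J$-torsor; \'etale locally on $\bP^1$, this is the usual action
on a Weierstrass curve. Fix an ample line bundle $H$, of degree $\delta$ on the
fibers, and put
$$\theta:S^\circ\ra J,\qquad \theta(x)=\cO(\delta x)\otimes H^{-1}.$$

By a {\em multisection} we mean an unramified morphism $\rho:R=\bP^1\ra S$ such
that $\eps\rho$ has positive degree $d$. It determines a point $Q=\theta\rho$
of $J$ over the function field of $R$. As $J_R$ is semiabelian, it is the
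identity component of its N\'eron model. After replacing $H$ by a multiple,
we may and do assume $Q\in J(R)$. We obtain morphisms
$$\rho_m=\rho+mQ:R\ra S,\qquad m\in\bZ,$$
with $\eps\rho_m=\eps\rho$. If $\rho$ and $Q$ are defined over $A$, so are all
the $\rho_m$.

We use the height pairing of \cite{Sd}. On a non-isotrivial elliptic surface it
is positive on points of infinite order, and
$\langle Z,Z\rangle=2(Z\cdot O)+O(1)$, where $O$ is the zero section. In
particular, if $Q$ has infinite order then the Weil heights
$\deg\rho_m^*H$ tend to infinity with $|m|$. The degree of $\rho_m$ onto its
image is at most $d$. Consequently:
\begin{enumerate}
\item[$(\ddagger)$] If $Q$ has infinite order, a given curve in $S$ does not
contain the image of $\rho_m$ for $|m|\gg0$. Over $A$ this holds modulo every
$\fp$, with a bound independent of $\fp$.
\end{enumerate}

\begin{lemm}\label{lemm:unram}
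If $1+\delta m$ is nonzero in the ground field, then $\rho_m$ is unramified.
\end{lemm}
\begin{proof}
The self-map $x\mapsto x+m\theta(x)$ of $S^\circ$ is equivariant for
multiplication by $1+\delta m$ on $J$, so it is \'etale. This settles the points
of $\rho^{-1}(S^\circ)$. The critical scheme $\Sigma$ of $\eps$ consists of
$24$ reduced points. It is defined by a Fitting ideal of
$\Omega^1_{S/\bP^1}$, so it is preserved by translations, also after base
change. Thus $\rho_m^{-1}(\Sigma)=\rho^{-1}(\Sigma)$ as schemes, and the
latter is reduced.
\end{proof}

A {\em crossing} is a point of $R$ over a critical value of $\eps$ at which
$\eps\rho$ is \'etale. At a crossing, every $\rho_m$ meets the singular
fiber transversally at a smooth point.

\begin{lemm}\label{lemm:cross}
Over $\bC$, a multisection has at least $20d+4$ crossings. If $d\ge2$ and
$\rho$ is birational onto its image, then $Q$ has infinite order.
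\end{lemm}
\begin{proof}
There are $24d$ points over the critical values, counted with multiplicity. By
the Hurwitz formula, ramification points account for at most $4d-4$ of them.

Suppose that $Q$ is torsion. Then the $d$ points of $\rho(R)$ in a general
fiber have torsion differences. By the first part, the monodromy $\gamma$
around some critical value fixes more than $5d/6$ of these points. The
monodromy group of $J$ is $\SL_2(\bZ)$ \cite[Ch.~II, \S 3]{FM}. So $\gamma$ has a
conjugate $\gamma'$ such that the two corresponding transvections generate
$\SL_2(\bZ)$. More than $2d/3>1$ of our points are fixed by both $\gamma$
and $\gamma'$. The difference of two of them is a nonzero element of
$(\bQ/\bZ)^2$ fixed by $\SL_2(\bZ)$, which is absurd.
\end{proof}

The second assertion applies to the normalization of a singular fiber of
another nodal fibration: here $d\ge2$, as $d$ is also the degree of $\eps$ on
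a curve of genus one.

From now on, assume that $Q$ has infinite order. Let $M\subset S$ be an integral
curve that is not a fiber, and let $T$ be the normalization of a component of
$M\times_{\bP^1}R$. The two maps $T\ra S$ differ by a point $P$ of $J$ over the
function field of $T$, so that $\rho+P$ has image $M$. An {\em $m$-point} is a
point $t\in T$, not over a critical value, such that $mQ(t)=P(t)$ while
$mQ-P$ has infinite order. At an $m$-point, $\rho_m$ meets $M$. For each $m$
there are finitely many of them.

\begin{lemm}\label{lemm:meet}
In any characteristic, as $m$ runs through an arithmetic progression, the
$m$-points form an infinite subset of $T$.
\end{lemm}
\begin{proof}
Let $T_0\subset T$ be a finite set containing the points over the critical
values. For $t\in T_0$, the integers $m$ with $((mQ-P)\cdot O)_t\ge N$ form at
most one coset of the subgroup $\{m:(mQ\cdot O)_t\ge N\}$. These subgroups
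decrease to zero as $N\ra\infty$. So for large $N$, infinitely many $m$ in the
progression avoid these cosets for all $t\in T_0$. Since
$(mQ-P)\cdot O\ra\infty$, for large such $m$ the section $mQ-P$ meets $O$
outside $T_0$.
\end{proof}

The proof of the next lemma is a form of the $p$-descent argument of
Voloch \cite{Vo}.

\begin{lemm}\label{lemm:trans}
Let $(S,\eps,\rho)$ be as above, over $\bC$. The ring $A$ can be chosen so that
the following holds for every $\fp$. If $M\subset S_\fp$ is an integral curve
that is not a fiber, then at infinitely many points of $M$ some unramified
$\rho_m$ has a branch transverse to $M$.
\end{lemm}
\begin{proof}
Let $p$ be the characteristic and $K$ the function field of $R_\fp$. We first
show that $Q\notin pJ(K^{\rm sep})$ when $p$ is large. If $p>24d$, the
$j$-invariant is not a $p$-th power in $K$, so $J(K^{\rm sep})$ has no
$p$-torsion. A solution of $pQ'=Q$ in $J(K^{\rm sep})$ would thus be unique,
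hence defined over $K$. The singular fibers over $R$ have type $I_n$ with
$n\le d$, so heights on $J(K)$ lie in $\frac1{d!}\bZ$. But
$\langle Q,Q\rangle$ is a positive number independent of $\fp$. This bounds $p$.

If $M\ra\bP^1$ is inseparable, then $M$ is tangent to the fibers at its smooth
points, whereas $\rho_m$ is transverse to them outside a fixed finite subset
of $R$. We conclude by Lemmas~\ref{lemm:unram} and \ref{lemm:meet}, taking
$m\equiv0\pmod p$.

Otherwise $T\ra\bP^1$ is separable, and we discard its ramification points and
the points over critical values. At least two classes $m$ modulo $p$ satisfy
$p\nmid1+\delta m$. One of them has a representative $m_0$ with
$Z=m_0Q-P\notin pJ(K^{\rm sep})$. Consider the curve
$$D=[p]^{-1}(Z)\subset J_T.$$
The generic fiber of $J$ is ordinary. Over $K^{\rm sep}$, the generic fiber of $D$
is therefore a union of $p$ local schemes of length $p$. None has a rational
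point, so each is the spectrum of a field. Thus $D$ is reduced, and has
finitely many singular points.

Suppose that $m=m_0+pm'$ and that $\rho_m$ is tangent to $M$ at an $m$-point
$t$. Then $Z+pm'Q$ vanishes to order two at $t$, so the section $-m'Q$ lies in
$D$ to first order. The tangent space of $D$ at $-m'Q(t)$ also contains the
vertical direction, which is killed by $[p]$. So this point of $D$ is
singular. That leaves only finitely many possibilities for $t$, and we conclude
as before.
\end{proof}

We shall need a theorem of Barroero and Capuano
\cite[Theorems 1.1 and 1.2]{BC}, which extends work of Masser and Zannier. Let
$T$ be a curve over $\bar\bQ$, let $P_1,\dots,P_n$ be independent sections of
a non-isotrivial elliptic scheme over $T$, and let $\psi$ be a nonconstant map
from $T$ to an elliptic curve or to $\bG_m$. Then there are only finitely
many $t$ for which $\psi(t)$ is torsion and the $P_i(t)$ are linearly dependent.

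\begin{lemm}\label{lemm:nontors}
Let $\eps,\eps'$ be distinct nodal fibrations on a complex K3 surface, and $E$
any fiber of $\eps$. There are a multisection $\rho$ of $\eps$ and a point
$r\in R$ such that $\rho(r)$ is a smooth point of $E$ and $\theta(\rho(r))$
has infinite order.
\end{lemm}
\begin{proof}
Let $\rho'$ normalize a singular fiber of $\eps$. Regard it as a multisection
of $\eps'$, and form $Q'$ and $\rho'_m$ with respect to $\eps'$. Taking $M=E$
gives a curve $T$ and a point $P'$. We show that some $\rho'_m$ will do.

Suppose first that everything is defined over $\bar\bQ$. Let $\psi$ be the map
$T\ra E$ followed by $\theta$, where the latter is defined, and let the $P_i$ be
a basis of $\bZ P'+\bZ Q'$ modulo torsion. The $P_i$ become dependent at every
$m$-point. By Lemma~\ref{lemm:meet} and the theorem just quoted, there are
arbitrarily large $m$ having an $m$-point at which $\psi$ is defined and has
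infinite order. The curve $\rho'_m$ meets $E$ and, by $(\ddagger)$, is not
contained in $E$. It is thus a multisection of $\eps$.

In general, spread the data out over a variety over $\bar\bQ$ and apply the
above at a closed point, obtaining $m$ and $r$. The map $\eps\rho'_m$ is finite
and flat in the family. So $r$ generizes to a point of the generic fiber mapping
to $E$, and a generization of a point of infinite order has infinite order.
\end{proof}

\section{Good fibers}
\label{sect:good}

Let $\pi:\cS\ra\bP^1$ be a non-isotrivial K3 fibration over $\bC$.

\begin{defi}
A smooth fiber $\cS_b$ is {\em good} if it has two distinct nodal fibrations
$\eps,\eps'$ whose fiber classes both have nonzero mass.
\end{defi}

\begin{prop}\label{prop:good}
There are infinitely many good fibers.
\end{prop}

The proof uses three known results.
\begin{enumerate}
\item[(a)] Let $\mathbf G$ be a connected semisimple group over $\bQ$ and
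$\Gamma\subset G=\mathbf G(\bR)^\circ$ an arithmetic lattice. If a connected
unipotent subgroup $U\subset G$ lies in no proper algebraic $\bQ$-subgroup, then
$\Gamma U$ is dense in $G$ (Ratner \cite{Ra}, Shah \cite[Prop.~3.2]{Sh}).
\item[(b)] Up to sign and reflections in $(-2)$-classes, a primitive isotropic
class on a projective K3 surface $S$ is the fiber class $F$ of a genus one
fibration. When the fibers are irreducible, the Jacobian K3 surface has the same
singular fibers, and its period is the Hodge structure on $F^\perp/F$, the
complement being taken in $H^2(S,\bZ)$. The latter is Mukai's description of the
moduli space of sheaves with vector $(0,F,0)$; see \cite[Ch.~8, 10, 11]{Hu}.
\item[(c)] Only finitely many lattices of rank at least three occur as $\NS(S)$
for a projective K3 surface $S$ whose automorphism group is infinite and has no
element of positive entropy (Brandhorst and Mezzedimi \cite{BM}, Yu \cite{Yu},
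following Nikulin).
\end{enumerate}

\begin{proof}
{\em Step 1: a set of periods.}
Let $\Lambda$ be the K3 lattice. Mark the fibers over a small disc $\Delta$, with
holomorphic period $\omega(t)\in\Lambda_\bC$ and polarization $h$. Let
$\iota\in\mathrm O(\Lambda_\bQ)$ be the reflection in $h$; it fixes each
$\omega(t)$. Choose a primitive isotropic $e\in h^\perp$. Let $\Omega_e$ be the
set of points of the K3 period domain orthogonal to $e$. It is preserved by
$\iota$, and it is an affine line bundle over the period domain $\cD$ of
$e^\perp/e$, which classifies marked Jacobian elliptic K3 surfaces.

Choose $N\ge2$ so that, for every lattice in (c) and every primitive isotropic
vector $F$ in it, the definite lattice $F^\perp/F$ has a vector $v$ with
$0<-v^2\le N$. This is possible because the ranks and discriminants of these
definite lattices are bounded. Consider the points of $\cD$ for which the Jacobian
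elliptic surface is nodal and there is no Hodge class $v\in e^\perp/e$ with
$0<-v^2\le N$. They form a dense open set, since a general Weierstrass K3 surface
is nodal and the hyperplanes $v^\perp$ are locally finite. Let
$\Omega'\subset\Omega_e$ be its preimage, and fix
$$\omega_*\in\Omega'\cap\iota\Omega'.$$

{\em Step 2: approximation.}
Let $G=\SO(\Lambda_\bR)^\circ$, and let $\Gamma$ be the arithmetic subgroup of all
$\gamma\in G$ such that $\gamma$ and $\iota\gamma\iota$ preserve $\Lambda$.
Write $\Pi_t$ for the plane spanned by the real and imaginary parts of $\omega(t)$.
No nonzero $v$ lies in all the $\Pi_t$: otherwise $\omega/(\omega\cdot v)$ would
have constant real part, and so be constant. Hence, after discarding a set of measure
zero, we can choose the origin $0\in\Delta$ so that $\Pi=\Pi_0$ contains no nonzero
rational vector, the period map is immersive at $0$, and all classes in
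$\NS(\cS_0)$ remain algebraic over $\Delta$.

No proper $\bQ$-subgroup contains $\SO(\Pi^\perp)^\circ$. Indeed, the decomposition
$$\so(\Lambda_\bR)=\so(\Pi^\perp)\oplus(\Pi\otimes\Pi^\perp)\oplus\so(\Pi)$$
shows that its derived Lie algebra would be $\so(\Pi^\perp)$, or $\so(v^\perp)$ for
some nonzero $v\in\Pi$. The vectors killed by this algebra would form a nonzero
rational subspace of $\Pi$.

For a nonzero isotropic $w\in\Pi^\perp$, let $U_w$ be the group of transvections
$$x\mapsto x+(x\cdot w)v-(x\cdot v)w-\tfrac12v^2(x\cdot w)w,$$
where $v$ runs through a complement to $\bR w$ in $\Pi^\perp\cap w^\perp$. These
groups generate $\SO(\Pi^\perp)^\circ$. So each of the countably many proper
$\bQ$-subgroups contains $U_w$ only for $w$ in a proper algebraic subset of the
isotropic cone. By (a) we can choose $w$ with $\Gamma U_w$ dense and
$w\cdot\omega'(0)\neq0$.

Choose $g\in G$ carrying $[\omega(0)]$ to $\omega_*$. After composing with an
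element of $\SO(\Pi^\perp)^\circ$, we have $gw\cdot e\neq0$. The product of $\Gamma$
with a compact subset of $U_w$ is nowhere dense. Hence there are elements
$$\gamma_n=g_nu_n\in\Gamma,\qquad g_n\ra g,\quad u_n\in U_w,\quad u_n\ra\infty.$$
If $u_n$ corresponds to $v_n$, then $c_n=-v_n^2/2\ra\infty$, and $u_n/c_n$ tends
to the endomorphism $x\mapsto(x\cdot w)w$. As $u_n$ fixes $\omega(0)$,
$$\gamma_n\,\omega(z/c_n)\longrightarrow g\omega(0)+z\,(\omega'(0)\cdot w)\,gw$$
locally uniformly for $z\in\bC$. The product of the limit with $e$ is a nonzero
multiple of $z$. By Hurwitz's theorem, $\gamma_n\omega(z/c_n)\cdot e$ has a simple
zero $z_n\ra0$.

Take $n$ large and put $b=z_n/c_n$, $\gamma=\gamma_n$, and $e_1=\gamma^{-1}e$. Then
$e_1\in\NS(\cS_b)$ has nonzero mass, $|h\cdot e_1|$ is as large as we like, and
$$[\gamma\omega(b)]\in\Omega'\cap\iota\Omega'.$$
The points $b$ tend to $0$. They are different from $0$, where all masses vanish, so
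there are infinitely many of them. By (b), the nef translate $F$ of $\pm e_1$ defines
a nodal fibration; its fibers are irreducible because $F^\perp/F$ has no Hodge class
of square $-2$. The same holds for
$$e_2=\iota e_1=(\iota\gamma\iota)^{-1}e,$$
since $[\iota\gamma\iota\,\omega(b)]=[\iota\gamma\omega(b)]\in\Omega'$.

{\em Step 3: the fiber $\cS_b$ is good.}
Suppose that $\NS(\cS_b)$ has rank two. If it contained a $(-2)$-class $v$, then
$v,e_1$ would be a basis. Writing $h=xv+ye_1$ and $h^2=2a$, we would get
$a=x(y\,v\cdot e_1-x)$. Thus $x$ would divide $a$, and
$|h\cdot e_1|\le x^2+a\le a^2+a$. For large $n$ there is therefore no
$(-2)$-class, and $e_1,e_2$ are themselves fiber classes, up to sign. They are not
proportional. They have the same mass, because they differ by a multiple of $h$.

Suppose that the rank is at least three. Since the fibers of $F$ are irreducible, the
Mordell-Weil group of its Jacobian acts on $\NS(\cS_b)$ by transvections along $F$,
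indexed by a lattice of full rank in the quotient $F^\perp/F$ formed in
$\NS(\cS_b)_\bQ$. In particular $\cS_b$ has infinitely many automorphisms. By the
choice of $N$ and (c), one of them has positive entropy. It moves $F$ to the class
$F'\neq F$ of another nodal fibration. The Mordell-Weil translates of $F'$ are
Zariski dense in the quadric of isotropic lines of $\NS(\cS_b)$. Mass is a nonzero
linear form, so infinitely many of these translates have nonzero mass.
\end{proof}

On a good fiber, each unramified $\rho_m$ is the first component of a simple chain
$\tilde\rho_m$, over $\bC$ or modulo $\fp$. If $\rho_m$ has nonzero mass we take
$\rho_m$ itself. If not, we attach the normalization of a singular fiber at a fixed
crossing. Moreover, no integral curve is a fiber of both $\eps$ and $\eps'$.
Lemmas~\ref{lemm:meet} and \ref{lemm:trans}, with $(\ddagger)$, now give:

\begin{coro}\label{coro:supply}
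Let $S$ be a good fiber.
\begin{enumerate}
\item Let $M\subset S$ be an integral curve and $M'\subset S$ any curve. Through
infinitely many points of $M$ there is a simple chain whose first component is not
contained in $M'$.
\item The ring $A$ can be chosen so that, for every $\fp$ and every integral curve
$M\subset S_\fp$, through infinitely many points of $M$ there is a simple chain
transverse to $M$ at that point.
\end{enumerate}
\end{coro}

\section{Deforming sections in positive characteristic}
\label{sect:modp}

We keep the notation of Section~\ref{sect:good} and explore the consequences of the
following hypothesis, which will be refuted in Section~\ref{sect:proof}.
\begin{enumerate}
\item[$(*)$] There is a section of canonical degree zero, and all sections lie in a
closed subset $W\subset\cS$ of pure dimension two.
\end{enumerate}
Let $W$ be defined and flat over $A$. A section over any field containing $A$ lies in
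$W$, since it descends to a finitely generated field, which embeds in $\bC$ over $A$.

\begin{prop}\label{prop:inW}
Assume $(*)$ and fix an integer $c\ge1$. The ring $A$ can be chosen so that, for every
$\fp$, each section $\sigma$ of $\cS_\fp$ with $K_\cS\cdot\sigma=0$ and
$h^0(\cN_\sigma)\le c$ lies in $W_\fp$.
\end{prop}
\begin{proof}
Choose $2c$ good fibers. Take $A$ so that they remain distinct modulo every $\fp$ and
satisfy Corollary~\ref{coro:supply}(2). Consider the simple combs $f$ in $\cS_\fp$
whose handle is not in $W_\fp$ and for which
$$h^0(\cN_f)+n\le c,$$
where $n$ is the number of teeth. They form an open subset of $\cM_\fp$, and we must
show that it is empty. If not, let $V$ be the open part of it where $h^0(\cN_f)$ is
minimal.

By Lemma~\ref{lemm:lift} and $(\dagger)$, the set $V$ has no isolated points. So it
contains a smooth connected curve $T$. Let $\xi\in H^0(\cN_f)$ be a nonzero tangent
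vector at a point $f\in T$. By Lemma~\ref{lemm:comb}(2), fewer than $2c$ points of the
handle are nodes or zeros of $\xi$. One of our good fibers, say $S$, avoids them all.
After shrinking $T$, intersecting the handle with $S$ defines an unramified morphism
$T\ra S$. Its image is dense in an integral curve $M$.

Corollary~\ref{coro:supply}(2) gives a comb $f'\in T$ and a simple chain through its
image, transverse to $M$. Attach this chain to $f'$. By Lemma~\ref{lemm:comb}(3),
$h^0$ drops, while $n$ increases by one. This contradicts minimality.
\end{proof}

\begin{prop}\label{prop:nonew}
Assume $(*)$. Let $f_0$ be an isolated point of $\cM_\bC$, with handle $\sigma$, and
let $\cS_b$ be a smooth fiber containing no tooth of $f_0$. For every sufficiently
large $A$ the following holds.

Let $g:L\ra\cS_b$ be a chain over $A$ and $\fp$ a maximal ideal. Suppose that $g_\fp$
has nonzero mass, that its first component is not contained in $W_\fp$, and that a
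smooth point $\bar r$ of $L_\fp$ on this component maps to $\sigma(b)_\fp$. Then:
\begin{enumerate}
\item $\bar r$ lifts to an $\hat A$-point of $L$ mapping to $\sigma(b)$, so that $f_0$
and $g$ form a comb $f$ over $\hat A$;
\item if $H^0(\cN_f)$ vanishes at the generic point of $\Spec\hat A$, it also vanishes
at the closed point.
\end{enumerate}
\end{prop}
\begin{proof}
Let $f_0$ have $n$ teeth. Choose $A$ so that the $A$-point $f_0$ is, as a set, a
connected component of $\cM$, so that $h^0(\cN_{f_0})$ is constant on $\Spec A$, and so
that Proposition~\ref{prop:inW} holds with $c=h^0(\cN_{f_0})+n+2$. These conditions
persist when $A$ is enlarged.

Let $\bar f$ be the comb in $\cS_\fp$ formed by $f_0$ and $g$, and let $B$ be the complete
local ring of $\cM_{\hat A}$ at $\bar f$. Since $g$ is unramified, the component of
$g^{-1}(\sigma(b))_{\hat A}$ through $\bar r$ is a closed subscheme $Z$ of $\Spec\hat A$.
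Gluing $f_0$ and $g$ over $Z$ embeds $Z$ in $\Spec B$.

Let $\fq\subset B$ be a prime over either the closed point or the generic point of
$\Spec\hat A$. We claim that $\fq\in Z$. First, the handle of the comb at $\fq$ lies in
$W$. Over the generic point this follows from $(*)$. Over the closed point it follows
from Proposition~\ref{prop:inW}: by parts (1) and (3) of Lemma~\ref{lemm:comb} and
semicontinuity, the handles of all combs near $\bar f$ have $h^0\le c$. By $(\dagger)$,
the node at $\bar r$ is not smoothed over $B/\fq$. So the comb over $B/\fq$ is the union
of a deformation of $(f_0)_\fp$ and a deformation of $g_\fp$. The former is $f_0$, by the
choice of $A$. The latter is $g$, because $H^0(\cN_{g_\fp})=0$. This proves the claim.

It follows that $\bar f$ is isolated in $\cM_\fp$. By Lemma~\ref{lemm:lift}, $B$ is
finite and flat over $\hat A$; also $\Spec B$ is open in $\cM_{\hat A}$. Thus $B$ has a
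prime over the generic point. By the claim, $Z=\Spec\hat A$, which is (1). Moreover the
generic fiber of $\Spec B$ has only one point, the rational point $f$. If $H^0(\cN_f)=0$
there, this point is reduced, so $B$ has rank one. Then $B=\hat A$ and
$H^0(\cN_{\bar f})=0$.
\end{proof}

\section{Construction of the sections}
\label{sect:proof}

\begin{lemm}\label{lemm:isolated}
Assume $(*)$. Then $\cM_\bC$ has an isolated point.
\end{lemm}
\begin{proof}
Simple combs exist, since a section of canonical degree zero is one. Let $n$ be the least
dimension of $\cM_\bC$ at a simple comb, and suppose that $n>0$. Take a smooth irreducible
open subset $V$ of $(\cM_\bC)_{\rm red}$, of dimension $n$, consisting of simple combs. By
Lemma~\ref{lemm:comb}(2) and Proposition~\ref{prop:good}, after shrinking $V$ there is a
good fiber $S\not\subset W$ such that intersection with the handle gives a nonconstant
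morphism $V\ra S$. Its image is dense in a component $M$ of the curve $W\cap S$.

By Corollary~\ref{coro:supply}(1), we can attach to some $f\in V$ a simple chain in $S$
whose first component is not in $W$. By $(\dagger)$, the new node persists in all nearby
combs. The new tooth is rigid, and its first component meets $W$ in a finite set, so the
point of attachment is fixed as well. The nearby combs thus come from one fiber of
$V\ra M$. That fiber has dimension $n-1$, a contradiction.
\end{proof}

We can now prove Theorem~\ref{theo:main}.

\begin{proof}
Sections are parametrized by a scheme locally of finite type, so their density is
unaffected by extensions of algebraically closed fields. We may therefore take $k=\bC$.
Blowing up a smooth curve which lies in a smooth fiber and meets $\sigma$ raises
$K_\cS\cdot\sigma$ by one, and does not change the generic fiber. So we may assume
$K_\cS\cdot\sigma=0$.

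Suppose that the sections are not dense, so that $(*)$ holds. Let $f_0$ be an isolated comb,
as in Lemma~\ref{lemm:isolated}, and from now on let $\sigma$ denote its handle. Discard the
good fibers which contain a tooth of $f_0$, those contained in $W$, and those in which $W$
contains a singular fiber of $\eps$. Infinitely many good fibers remain. Indeed, the curves
$W\cap\cS_b$ have bounded degree, and there are only finitely many rigid rational curves of
bounded degree in $\cS$.

\

{\em Case 1: for some remaining good fiber $\cS_b$, the point $x=\sigma(b)$ is not a critical
point of $\eps$.}

Let $E$ be the fiber of $\eps$ through $x$, and $J_E$ the corresponding fiber of $J$, which is
an elliptic curve or $\bG_m$. Choose $\rho$ and $r$ as in Lemma~\ref{lemm:nontors}, and put
$$q=Q(r),\qquad a=x-\rho(r)\in J_E.$$
Then $q$ has infinite order, and $\rho_m(r)-x=mq-a$. Choose $A$ as in
Proposition~\ref{prop:nonew} and so that $q,a\in J_E(A)$. We also require that $1+\delta$ be
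invertible, and that the points of $R$ over $\eps(x)$ be $A$-points with distinct reductions.

Let $m$ run through the integers for which $1+\delta m$ is a power of $1+\delta$. For these,
$\rho_m$ is unramified modulo every $\fp$. By Siegel's theorem, in the form given by Lang
\cite{La}, the complement of the origin in an elliptic curve or in $\bG_m$ has finitely many
points over a finitely generated domain of characteristic zero. The points $mq-a$ are distinct.
So for every large $m$ there is a maximal ideal $\fp$ with
$$\rho_m(r)\equiv x\pmod{\fp},\qquad\text{although}\quad\rho_m(r)\neq x.$$
By $(\ddagger)$, for large $m$ the reduction of $\rho_m$ is not contained in $W_\fp$.

Let $g$ be $\rho_m$, or $\rho_m$ with a singular fiber attached at a crossing other than $r$,
whichever has nonzero mass modulo $\fp$. By Proposition~\ref{prop:nonew}(1), the reduction of
$r$ lifts to a point $\tilde r\in R(\hat A)$ with $\rho_m(\tilde r)=x$. This point lies over
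$\eps(x)$, so $\tilde r=r$. That is a contradiction.

\

{\em Case 2: for every remaining good fiber $\cS_b$, the point $\sigma(b)$ is the node of a
singular fiber of $\eps$.}

Each such singular fiber gives two simple chains through $\sigma(b)$, with different tangent
lines. Start from the comb $\sigma$. As long as the normal bundle has a nonzero section $\xi$,
choose an unused good fiber $\cS_b$ with $\xi(\sigma(b))\neq0$, and attach one of the two chains,
not tangent to this vector. By Lemma~\ref{lemm:comb}, we reach a comb $f_1$ with handle $\sigma$
and $H^0(\cN_{f_1})=0$.

Take one more of the remaining good fibers, $\cS_b$. Let $g_0:\bP^1\ra\cS_b$ normalize the singular
fiber of $\eps$ through $\sigma(b)$, with $g_0(\infty)=\sigma(b)$. It has mass $\mu_0\neq0$ and
is not contained in $W$. Let $\tau$ and $u$ be given by Lemma~\ref{lemm:det} for $f_1$ and $g_0$.
As a multisection of $\eps'$, the curve $g_0$ has at least $44$ crossings. Choose one, $\tau=y$, with
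$$y\neq0,\infty,\qquad u+y^2\neq0.$$
At $y$, attach the normalization $g_1$ of the singular fiber of $\eps'$ through $g_0(y)$; let
$\mu_1$ be its mass. At a different point of $g_1$, which is a crossing for $\eps$, attach the
normalization of the singular fiber $\Phi$ of $\eps$ passing through it. Continue with $j-1$ further
copies of the normalization of $\Phi$, gluing consecutive copies along opposite branches of the node.
For each $j\ge1$ this yields a chain $g^{(j)}$ through $\sigma(b)$, of mass $\mu_0+\mu_1+j\mu_0$.
Attached to $f_1$, it gives a comb for which the determinant in Lemma~\ref{lemm:det} is
$$D_j=u\mu_0+(u+y^2)(\mu_1+j\mu_0).$$

These chains are assembled from finitely many pieces, so they are all defined over one ring $A$.
Choose $A$ as in Proposition~\ref{prop:nonew} for $f_1$. We require that $\mu_0$, $y$, and $u+y^2$
be units, and that $g_0$ lie in no $W_\fp$. There is a homomorphism from $A$ onto some prime field
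$\bF_p$: specialize to a number field and take a large, completely split prime. Let $\fp$ be its
kernel. The coefficient of $j$ in $D_j$ is a unit, so we can choose $j$ with
$$D_j\equiv0\pmod{\fp},\qquad D_j\neq0.$$
The mass of $g^{(j)}$ is nonzero modulo $\fp$, for otherwise we would have $D_j\equiv-\mu_0y^2$.
By Lemma~\ref{lemm:det}, our comb is infinitesimally rigid in characteristic zero but not modulo
$\fp$. This contradicts Proposition~\ref{prop:nonew}(2).
\end{proof}

\section{Examples}
\label{sect:examples}

Corollary~\ref{coro:CY} is immediate from Theorem~\ref{theo:main}. A section exists, for instance,
whenever some genus zero Gromov-Witten invariant of degree one over $\bP^1$ is nonzero. In that case
the corollary applies to all non-isotrivial members of the deformation family of the fibration.

For a concrete class of examples, let $V$ be a smooth Fano threefold, and let
$$\cS=\{s^2F_0+stF_1+t^2F_2=0\}\subset\bP^1\times V,\qquad F_i\in H^0(V,-K_V),$$
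be smooth. This is a Calabi-Yau threefold fibered in K3 surfaces. The three ample divisors $F_i=0$
have a common point, which gives a section. Thus sections are dense on every such threefold that is
not isotrivial. For $V=\bP^3$ these are the smooth hypersurfaces of bidegree $(2,4)$.

We turn to Corollary~\ref{coro:pencil}. A pencil in the sense of \cite{HT} is obtained by blowing up
a smooth base curve in the smooth locus of a projective threefold. The fibers of the exceptional
divisor are sections with normal bundle $\cO\oplus\cO(-1)$. After resolving the singularities, which
are disjoint from them, these sections have canonical degree $-1$, and Theorem~\ref{theo:main}
applies. For the last assertion, take a quartic surface over $\bQ$ of geometric N\'eron-Severi rank
one \cite{vL}, and a second smooth quartic over $\bQ$, meeting it transversally and not
geometrically isomorphic to it. They span a non-isotrivial pencil. Its generic member has geometric
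rank one, because specialization is injective on N\'eron-Severi groups.

\section{Limitations}
\label{sect:limit}

Let $\pi:\cS\ra B$ be a non-isotrivial K3 fibration over a curve of any genus $g$. The line bundle
$\cL=\pi_*\omega_\pi$ has positive degree, and $\omega_\pi$ differs from $\pi^*\cL$ by an effective
vertical divisor. For a section $\sigma$ we therefore have
$$\chi(\cN_\sigma)=-K_\cS\cdot\sigma\le2-2g-\deg\cL.$$
So a section of nonnegative expected dimension can exist only when $B=\bP^1$, and
Theorem~\ref{theo:main} covers every such case. When the expected dimension is negative,
Lemma~\ref{lemm:lift} fails, and our argument gives no information about potential density.

We also do not prove that a first section exists on a K3-fibered Calabi-Yau threefold. Finally, we
have no control over the fields of definition of the new sections, so the theorem has no direct
consequence for K3 surfaces over number fields.

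\begin{thebibliography}{99}

\bibitem{BC} F.~Barroero and L.~Capuano, {\em Unlikely intersections in products of families of
elliptic curves and the multiplicative group}, Q. J. Math. {\bf 68} (2017); arXiv:1606.02063.

\bibitem{BHT} F.~Bogomolov, B.~Hassett, and Yu.~Tschinkel, {\em Constructing rational curves on K3
surfaces}, Duke Math. J. {\bf 157} (2011).

\bibitem{BT} F.~Bogomolov and Yu.~Tschinkel, {\em Density of rational points on elliptic K3
surfaces}, Asian J. Math. {\bf 4} (2000).

\bibitem{BM} S.~Brandhorst and G.~Mezzedimi, {\em Borcherds lattices and K3 surfaces of zero
entropy}, arXiv:2211.09600.

\bibitem{Ca} F.~Campana, {\em Orbifolds, special varieties and classification theory}, Ann. Inst.
Fourier {\bf 54} (2004).

\bibitem{CGL} X.~Chen, F.~Gounelas, and C.~Liedtke, {\em Curves on K3 surfaces}, Duke Math. J.
{\bf 171} (2022).

\bibitem{FM} R.~Friedman and J.~Morgan, {\em Smooth four-manifolds and complex surfaces}, Springer,
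1994.

\bibitem{GHS} T.~Graber, J.~Harris, and J.~Starr, {\em Families of rationally connected varieties},
J. Amer. Math. Soc. {\bf 16} (2003).

\bibitem{HT} B.~Hassett and Yu.~Tschinkel, {\em Potential density of rational points for K3 surfaces
over function fields}, Amer. J. Math. {\bf 130} (2008); arXiv:math/0604222.

\bibitem{Hu} D.~Huybrechts, {\em Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem{La} S.~Lang, {\em Integral points on curves}, Publ. Math. IH\'ES {\bf 6} (1960).

\bibitem{LL} J.~Li and C.~Liedtke, {\em Rational curves on K3 surfaces}, Invent. Math. {\bf 188}
(2012).

\bibitem{Li} Z.~Li, {\em Sections of Calabi-Yau threefolds with K3 fibration}, Trans. Amer. Math.
Soc. {\bf 366} (2014).

\bibitem{vL} R.~van Luijk, {\em K3 surfaces with Picard number one and infinitely many rational
points}, Algebra Number Theory {\bf 1} (2007).

\bibitem{Ra} M.~Ratner, {\em Raghunathan's topological conjecture and distributions of unipotent
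flows}, Duke Math. J. {\bf 63} (1991).

\bibitem{Sh} N.~Shah, {\em Uniformly distributed orbits of certain flows on homogeneous spaces},
Math. Ann. {\bf 289} (1991).

\bibitem{Sd} T.~Shioda, {\em On the Mordell-Weil lattices}, Comment. Math. Univ. St. Pauli {\bf 39}
(1990).

\bibitem{Ve} M.~Verbitsky, {\em Ergodic complex structures on hyperk\"ahler manifolds}, Acta Math.
{\bf 215} (2015); erratum, arXiv:1708.05802.

\bibitem{Vo} J.~F.~Voloch, {\em Explicit $p$-descent for elliptic curves in characteristic $p$},
Compositio Math. {\bf 74} (1990).

\bibitem{Yu} X.~Yu, {\em K3 surface entropy and automorphism groups}, J. Algebraic Geom. {\bf 34}
(2025).

\end{thebibliography}

\end{document}
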